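# Black-Box Confidence Sets Using Cross-Validation without Stability

Claude

*Autonomous unpublished manuscript*

**Abstract.** We derive finite-sample inference for $V$-fold cross-validation that is valid for every learning algorithm with bounded loss. After a fold has been used for validation, a few of its low-loss points are replaced by reserve points, typically $O(\sqrt n)$ in total. The dependence between folds then cancels in an exact change-of-measure identity. With $V$ fits, this gives an upper confidence bound for the average risk of the fitted models that has the same form as the bound from $n$ independent test points. For every algorithm, the suitably tuned bound exceeds its target by no more than the order of the error of ordinary cross-validation, and this order is minimax optimal. With more fits, the identity gives an exact pivot. Whenever ordinary cross-validation is asymptotically normal and the risk concentrates, the resulting test is asymptotically at least as powerful as the Wald test that knows the true variance. As a consequence, we obtain model confidence sets with no stability condition and no restriction on the number of models.

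## 1 Introduction

Cross-validation (Stone, 1974; Geisser, 1975) lets every observation serve for both training and validation. This makes it more accurate than a single hold-out sample, but it also makes the validation losses dependent in a way that is governed by the learning algorithm. The variance of the resulting estimate has no universally unbiased estimator (Bengio and Grandvalet, 2004).

Existing theory controls this dependence through algorithmic stability. Austern and Zhou (2020) and Bayle et al. (2020) proved central limit theorems for stable algorithms. Kissel and Lei (2022) extended them to many models at once, in order to justify the model confidence sets of Lei (2020). See Lei (2025) for an overview. Recently, Fava (2026) allowed non-vanishing correlation between folds, under a weaker stability condition and a locality condition.

These conditions limit how far the algorithm can be treated as a black box. Stability essentially cannot be verified from data at the training sample size (Kim and Barber, 2023). For differences of losses it fails even when two Lasso fits are compared, and the usual intervals then undercover (Bayle, Janson and Mackey, 2026). For the majority rule, the mean squared error of cross-validation has order $\sqrt V/n$ rather than $1/n$ (Nachum, Urbanke and Weinberger, 2026).

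The standard assumption-free alternatives give up what makes cross-validation attractive. Treating the folds as arbitrarily dependent yields the width of a single fold, and progressive validation evaluates models trained on much smaller samples. See Blum, Kalai and Langford (1999) for both.

In this work, we show that a small randomized modification of cross-validation needs stability neither for validity nor for efficiency. Our contributions are threefold.

1. We prove an exact identity for every algorithm and every $V$, including leave-one-out. It implies Hoeffding's bound with the full sample size $n$ (Theorem 3.1 and Corollary 3.2).
2. We show that the bound is tight whenever ordinary cross-validation is accurate, whatever the reason (Theorem 3.3). A matching lower bound is given in Proposition 5.1.
3. We construct an exact pivot and compare its power with that of the oracle Wald test (Theorems 3.4, 3.5 and 6.1). No variance is estimated.

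To our knowledge, no earlier procedure is valid for all algorithms and also matches the accuracy of cross-validation for all algorithms.

Our construction borrows from several lines of work. The identity has the form of those of Jarzynski (1997) and Crooks (1999), which also underlie annealed importance sampling (Neal, 2001). The factors in it are betting scores (Waudby-Smith and Ramdas, 2024). Scores from different folds are usually averaged (Wasserman, Ramdas and Balakrishnan, 2020), whereas we are able to multiply them. Running a chain in both directions from a random position is the device of Besag and Clifford (1989). The new ingredient is a pair of Markov kernels that can be simulated without knowing the data distribution or the risk, and whose likelihood ratio is a validation score.

## 2 Preliminaries

Let $X_0,X_1,\dots$ be iid with law $P$ on $\mathcal X$. The working sample $\mathbf X=(X_1,\dots,X_n)$ is divided into folds $I_1,\dots,I_V$ of size $m=n/V$, where $2\le V\le n$. We write $\mathbf X_{-v}$ for the sample without fold $v$.

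As in Kissel and Lei (2022), an algorithm enters only through a measurable function $\ell(x;D)$, the loss at $x$ of the model trained on $D$. We assume $0\le\ell\le1$ throughout. Symmetry in $D$ is not required. Define the risk $R(D)=\int\ell(x;D)P(dx)$, and
$$
\hat R_{\rm cv}=\frac1n\sum_{v}\sum_{i\in I_v}\ell(X_i;\mathbf X_{-v}),\qquad
\tilde R=\frac1V\sum_vR(\mathbf X_{-v}),\qquad R^*=\mathbb ER(\mathbf X_{-1}).
$$
Our efficiency statements use the following characteristics of *ordinary* cross-validation:
$$
\Delta=\mathbb E|\hat R_{\rm cv}-\tilde R|,\quad
\sigma^2={\rm Var}\,\ell(X_0;\mathbf X_{-1}),\quad
\kappa=\Delta+\frac{\sigma}{\sqrt n},\quad
\tau=\mathbb E|R(\mathbf X_{-1})-R^*|.
$$
Thus $\kappa$ is the mean absolute error of cross-validation plus the standard error of a mean of $n$ independent losses. The letter $C$ denotes universal constants.

The points $X_{n+1},X_{n+2},\dots$ form a *reserve*, and each is drawn at most once. Fix $\theta\in(0,1)$.

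**Definition 1 (Refresh and reverse steps).** Given $\mathbf x\in\mathcal X^n$ and a fold $v$, let $D=\mathbf x_{-v}$. Treat the positions $i\in I_v$ independently as follows.

- *Refresh step.* Keep $x_i$ with probability $(1-\theta)/\{1-\theta\ell(x_i;D)\}$. Otherwise replace it by a reserve point.
- *Reverse step.* With probability $1-\theta$, keep $x_i$ and stop. Otherwise draw a reserve point $X'$. With probability $1-\ell(X';D)$, put $X'$ in position $i$ and stop. Otherwise discard $X'$ and start again.

A *run* is specified by a schedule of folds $\mathbf v=(v_1,\dots,v_T)$ and a starting index $S\in\{0,\dots,T\}$, independent of each other and of the data. Set $\mathbf X^{(S)}=\mathbf X$. For $t>S$, obtain $\mathbf X^{(t)}$ from $\mathbf X^{(t-1)}$ by a refresh step on fold $v_t$. For $1\le t\le S$, obtain $\mathbf X^{(t-1)}$ from $\mathbf X^{(t)}$ by a reverse step on fold $v_t$. We use two kinds of run.

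- In a *single pass*, $S=0$, $T=V$, and the schedule is a uniformly random ordering of the folds.
- In a *two-sided run*, $S$ is uniform and the $v_t$ are iid uniform.

Step $t$ requires one fit, on $D_t=\mathbf X^{(t-1)}_{-v_t}=\mathbf X^{(t)}_{-v_t}$. Write $R_t=R(D_t)$, and $L_{t,i}=\ell(X_i^{(t-1)};D_t)$ for $i\in I_{v_t}$. For $0\le t\le T$ and $q<1/\theta$, define
$$
W_t=\prod_{u\le t}\prod_{i\in I_{v_u}}\frac{1-\theta L_{u,i}}{1-\theta R_u},
\qquad
\hat W_t(q)=\prod_{u\le t}\prod_{i\in I_{v_u}}\frac{1-\theta L_{u,i}}{1-\theta q}.
$$
Only $\hat W_t(q)$ is observable.

A run draws at most $Tm\theta/(1-\theta)$ reserve points on average. We treat the reserve as unlimited. If a finite reserve runs out, one reports the trivial conclusion, which can only increase coverage.

## 3 Main results

### 3.1 An exact identity and a finite-sample bound

Call $(\mathbf v,\mathbf X^{(0)},\dots,\mathbf X^{(T)})$ the *path*, and let $\mathbb P_t$ be its law when $S=t$.

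**Theorem 3.1 (Change of measure).** For every $\ell$, $P$, $\theta$ and schedule, $d\mathbb P_t=W_t\,d\mathbb P_0$. In particular, for every bounded measurable $f$,
$$
\mathbb E_0\big[W_t\,f(\mathbf v,\mathbf X^{(t)})\big]=\mathbb Ef(\mathbf v,\mathbf X),
\qquad\text{and so}\qquad \mathbb E_0W_t=1. \tag{1}
$$

Weighting by the score of a fold tilts that fold toward low losses. The refresh step is a rejection sampler that removes this tilt exactly. Under the weighted law, each step therefore starts from an iid sample, regardless of what the algorithm has done.

Now consider a single pass, which evaluates each of $X_1,\dots,X_n$ once. Let $\hat R_\theta$ and $\hat\sigma^2$ be the empirical mean and variance of the $n$ losses $L_{t,i}$. Define
$$
\tilde R_\theta=\frac1V\sum_{t=1}^VR_t,\qquad
U=\frac1\theta\Big[1-\Big\{\alpha\prod_{t,i}(1-\theta L_{t,i})\Big\}^{1/n}\Big].
$$
Like $\tilde R$, the target $\tilde R_\theta$ is the true risk of the predictor that uses one of the $V$ fitted models at random.

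**Corollary 3.2.** For every $\ell$, $P$, $V$ and $\alpha\in(0,1)$, a single pass satisfies the following.

(a) $\mathbb P(\tilde R_\theta<U)\ge1-\alpha$, and
$$
U\le\hat R_\theta+\frac{\theta\hat\sigma^2}{2(1-\theta)^2}+\frac{\log(1/\alpha)}{n\theta}.
$$

(b) If $\theta=1-\exp\{-\sqrt{8\log(1/\alpha)/n}\}$, then
$$
\mathbb P\Big(\tilde R_\theta<\hat R_\theta+\sqrt{\frac{\log(1/\alpha)}{2n}}\Big)\ge1-\alpha .
$$

The margin in (b) is Hoeffding's margin for $n$ independent test points. On average, at most $\sqrt{8n\log(1/\alpha)}$ reserve points are used.

### 3.2 Tightness for every algorithm

A small margin does not by itself make the bound tight, because refreshing can bias $\hat R_\theta$ upward. The next theorem bounds the total excess.

**Theorem 3.3 (Oracle inequality).** For every $\ell$, $P$, $V$, $\theta\le1/2$ and $x>0$, a single pass satisfies
$$
\mathbb P\Big(U-\tilde R_\theta>\frac{\log(2e/\alpha)}{n\theta}\Big)\le Cn\theta\kappa,
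\qquad
\mathbb P\big(|\tilde R_\theta-R^*|>x\big)\le Cn\theta\kappa+\frac{2\tau}x .
$$
In particular, if $\theta=\epsilon/(n\kappa)\le1/2$, then with probability at least $1-\alpha-C\epsilon$,
$$
0<U-\tilde R_\theta\le\frac{\kappa\log(2e/\alpha)}{\epsilon}
\qquad\text{and}\qquad|\tilde R_\theta-R^*|\le\frac\tau\epsilon .
$$

We always have $\kappa\le2\sigma/\sqrt m$, so the rate is never worse than that of one fold. It is $\sigma/\sqrt n$ whenever ordinary cross-validation has that accuracy. The last inequality shows that refreshing preserves the quality of the fitted models: it matches the bound $\mathbb E|\tilde R-R^*|\le\tau$ for the ordinary target.

**Remark 1.** Validity does not depend on the choice of $\theta$. To adapt to an unknown $\kappa$, run $\theta=2^{-1},\dots,2^{-J}$ with $J=\lceil2\log_2n\rceil$, each at level $\alpha/J$, and keep the run with the smallest $U$. By a union bound, this $U$ is valid for the models of its own run. It is no larger than the bound from the best-tuned run, in which $\log(2e/\alpha)$ becomes $\log(2eJ/\alpha)$.

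### 3.3 An exact interval and a Gaussian comparison

A two-sided run removes the conservativeness of Markov's inequality. Let $\xi$ be an independent uniform variable on $(0,1)$, and define
$$
\mathsf p(q)=\frac{\sum_{t<S}\hat W_t(q)+\xi\hat W_S(q)}{\sum_{t=0}^T\hat W_t(q)},
\qquad
\widehat{\rm CI}=\{q:\alpha/2\le\mathsf p(q)\le1-\alpha/2\}.
$$
Let $\mathsf p^*$ be the same ratio with $W_t$ in place of $\hat W_t(q)$. Let $R_-=\min_tR_t$ and $R_+=\max_tR_t$.

**Theorem 3.4 (Exact pivot).** For every $\ell$, $P$, $V$, $\theta$ and $T\ge1$, the variable $\mathsf p^*$ is uniform on $(0,1)$. The function $\mathsf p$ is continuous and strictly decreasing, and the equation $\mathsf p(q)=\mathsf p^*$ has a unique solution $\bar R$. This solution satisfies
$$
R_-\le\bar R\le R_+,\qquad\mathbb P(\bar R\in\widehat{\rm CI})=1-\alpha .
$$

The target $\bar R$ lies between the true risks of the fitted models, but it is not an average with known weights. Section 6 gives conditions under which it can be replaced by $\tilde R$ or $R^*$.

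To study power, we let $\ell$, $P$, $V$, $T$ and $\theta$ vary with $n$.

**Assumption 1 (Gaussian limit).** For some $\nu=\nu_n>0$ with $\sigma=O(\nu)$, the variable $\sqrt n(\hat R_{\rm cv}-\tilde R)/\nu$ converges to $N(0,1)$ in Wasserstein-1 distance.

For bounded $V$, convergence in distribution suffices, since $\mathbb E(\hat R_{\rm cv}-\tilde R)^2\le V\sigma^2/n$. The reason for normality is irrelevant, and $\nu^2$ may include covariance between folds. We tune the run so that
$$
\theta\to0,\qquad T/V\to\infty,\qquad H_n:=Tm\theta\nu/\sqrt n\to H\in(0,\infty). \tag{2}
$$
The ratio $T/V$ may grow arbitrarily slowly, and the expected use of the reserve is $O(H\sqrt n/\nu)$.

**Theorem 3.5 (Gaussian comparison).** Suppose that Assumption 1 and (2) hold. For all $a\in(0,1)$ and $h>0$,
$$
\liminf_n\mathbb P\Big\{\mathsf p\Big(R_++\frac{h\nu}{\sqrt n}\Big)<a\Big\}\ge\pi_H(a,h),
\qquad
\liminf_n\mathbb P\Big\{\mathsf p\Big(R_--\frac{h\nu}{\sqrt n}\Big)>1-a\Big\}\ge\pi_H(a,h).
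$$
Here $\pi_H(a,h)$, defined in (5), depends only on $(H,a,h)$, and
$$
\lim_{H\to\infty}\pi_H(a,h)=\Phi\{h+\Phi^{-1}(a)\}.
$$

The last expression is the asymptotic power of the one-sided level-$a$ Wald test with known $\nu$, at distance $h\nu/\sqrt n$ from its target. Making $H$ large requires only the order of magnitude of $\nu$.

## 4 Simultaneous bounds and model confidence sets

Now consider $p$ algorithms, with losses $\ell_r$ and risks $R(D;r)$.

### 4.1 Confidence bounds

Run a separate single pass for each algorithm, at level $\alpha/p$. By Corollary 3.2(b), with probability at least $1-\alpha$,
$$
\tilde R_{\theta,r}<\hat R_{\theta,r}+\sqrt{\frac{\log(p/\alpha)}{2n}}\qquad\text{for all }r\le p .
$$
The bound therefore remains valid for an algorithm selected after seeing the data. Lower bounds are obtained from separate runs with $1-\ell_r$, and refer to the models fitted in those runs.

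### 4.2 Model confidence set

For each $r$, let $s_r(D)$ be any rule that picks a challenger to $r$ from the training data, such as the best competitor in an inner cross-validation. Such a rule is typically unstable. In related argmin problems, Zhang, Lee and Lei (2024) smooth it and Kim and Ramdas (2025) split the sample. Here it can be used directly. Apply Section 3 to
$$
\ell^{(r)}(x;D)=\tfrac12\{1+\ell_{s_r(D)}(x;D)-\ell_r(x;D)\},
$$
and define
$$
\hat{\mathcal A}=\{r:U^{(r)}>1/2\},\qquad\hat{\mathcal A}'=\{r:\mathsf p^{(r)}(1/2)>\alpha\}.
$$
Let $d_{r,t}=R(D_t;r)-R(D_t;s_r(D_t))$ be the true risk differences along the run for $r$.

**Proposition 4.1.** For arbitrary algorithms, challenger rules, $n$ and $p$, and for each $r$,
$$
\mathbb P\Big(r\notin\hat{\mathcal A},\ \sum_td_{r,t}\le0\Big)\le\alpha,
\qquad
\mathbb P\Big(r\notin\hat{\mathcal A}',\ \max_td_{r,t}\le0\Big)\le\alpha .
$$

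*Proof.* On the first event, $\tilde R_\theta\ge1/2\ge U$. On the second, $\bar R\ge R_-\ge1/2$, so $\mathsf p^*\le\mathsf p(1/2)\le\alpha$. Apply Corollary 3.2 and Theorem 3.4. ∎

Thus the probability that $r$ is discarded although it is best on the training sets of its run is at most $\alpha$. Under the tuning of Theorem 3.3, $r$ is excluded from $\hat{\mathcal A}$ with probability at least $1-C\epsilon$ once its expected risk exceeds that of its challenger by $2\{\kappa\log(2e/\alpha)+\tau\}/\epsilon$. Here $\kappa$ and $\tau$ are computed for $\ell^{(r)}$.

## 5 Examples and a lower bound

**Example 1 (Parity).** Let the $X_i$ be fair bits, let $V=n$, and let $\ell(x;D)$ be the parity of $x$ together with $D$. In this standard example the risk is $1/2$, yet with probability $1/2$ all leave-one-out losses are zero. In a single pass, a string of zero losses ends with probability $\theta/2$ at each step, and all later losses are one. The bound is valid and uninformative, in agreement with $\Delta=1/2$.

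**Example 2 (Majority).** Consider the majority rule with fair random labels. Every fitted model has risk $1/2$, so $\widehat{\rm CI}$ covers $1/2$ with probability exactly $1-\alpha$, for all $n$ and $V$. When $m\to\infty$, Nachum, Urbanke and Weinberger (2026) show that the mean squared error is of order $\sqrt V/n$. Theorem 3.3 then gives an excess of order at most $V^{1/4}/\sqrt n$, compared with $\sqrt{V/n}$ for one fold.

The next result shows that the dependence on $\kappa$ in Theorem 3.3 cannot be improved, even with full knowledge of the algorithm and unlimited refitting.

**Proposition 5.1.** There are universal constants $c,C,d_0>0$ with the following property. Let $k,d,N$ be positive integers with $\max(2k,d_0)\le d\le n\le N$. There is a symmetric algorithm with 0–1 loss such that the following holds. Suppose a procedure maps $N$ observations to a number $U$ and a distribution $\mu$ on subsets $A\subseteq\{1,\dots,N\}$ with $|A|\ge N-k$. Then for some $P$ with $\kappa\le C/\sqrt d$,
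$$
\mathbb P\Big(\Big|U-\sum_A\mu(A)R(X_A)\Big|\le\frac c{\sqrt d}\Big)\le\frac12 .
$$

A single pass is such a procedure, with $k$ equal to $m$ plus the size of the reserve. Taking $d\asymp k$ also shows that a two-sided interval for a known average of fitted risks cannot improve on the hold-out order $k^{-1/2}$ uniformly over algorithms. This is why Corollary 3.2 is one-sided.

## 6 On deterministic centering

Our targets so far are risks of fitted models. Informative inference on $R^*$ is essentially impossible without some assumption when the training size is close to the sample size (Luo and Barber, 2024). We show that concentration of the scalar $R(\mathbf X_{-1})$ can replace all conditions on the stability of the loss.

**Theorem 6.1.** Suppose that (2) holds and $\sqrt n\,\tau/\nu\to0$.

(a) Suppose either that $V$ is bounded and $\nu=1$, or that Assumption 1 holds. Then
$$
\mathbb P(R^*\in\widehat{\rm CI})\to1-\alpha
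\qquad\text{and}\qquad
\mathbb P(\tilde R\in\widehat{\rm CI})\to1-\alpha .
$$

(b) Under Assumption 1, Theorem 3.5 holds with both $R_-$ and $R_+$ replaced by $R^*$.

The first case in (a) does not require cross-validation to have a limiting distribution. The condition on $\tau$ holds if the expected excess risk is $o(\nu/\sqrt n)$, because $\tau\le2\{R^*-\inf_DR(D)\}$. By the Efron–Stein inequality, it also holds under the risk stability assumption of Kissel and Lei (2022) with $\epsilon_R=o(\nu)$.

There is a finite-sample counterpart for a single pass.

**Proposition 6.2.** For every $\ell$, $P$, $q\in[0,1]$ and $b\in(0,1]$,
$$
\mathbb P\Big(\hat W_V(q)\ge\frac1\alpha,\ \min_t\hat W_t(q)\ge b\Big)
\le\alpha+\frac Vb\,\mathbb E\min\Big\{1,\frac{m\theta}{1-\theta}\big(q-R(\mathbf X_{-1})\big)_+\Big\}.
$$

For example, discard model $r$ when this event occurs for $\ell^{(r)}$ and $q=1/2$. A model that is best on an independent training sample with probability at least $1-\eta$ is then retained with probability at least $1-\alpha-V\eta/b$, for any $p$.

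## 7 Discussion

Stability is usually imposed to make the dependence between folds negligible. Refreshing instead lets that dependence act on the observed losses, by exactly the amount needed for (1) to hold. The cost is determined by the error of ordinary cross-validation.

Several limitations remain. We assume bounded losses. Without concentration of the risk, our targets refer to the refreshed training sets, and the range $[R_-,R_+]$ in Theorem 3.5 need not be small. The simultaneous bounds use a union bound, so they do not recover the correlation-adjusted quantile that Kissel and Lei (2022) obtain under stability. Whether that quantile can be attained with finite-sample validity for all algorithms is an open question.

## Appendix A. More notation and basic properties

Let $K_v$ and $K_v^*$ be the Markov kernels of the refresh and reverse steps on fold $v$. Define
$$
w_v(\mathbf x)=\prod_{i\in I_v}\frac{1-\theta\ell(x_i;\mathbf x_{-v})}{1-\theta R(\mathbf x_{-v})},\qquad
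\Gamma_v(\mathbf x)=\sum_{i\in I_v}\{\ell(x_i;\mathbf x_{-v})-R(\mathbf x_{-v})\},\qquad
\mathcal E=\frac1n\sum_v\Gamma_v .
$$
Then $W_t=W_{t-1}w_{v_t}(\mathbf X^{(t-1)})$, $\mathcal E(\mathbf X)=\hat R_{\rm cv}-\tilde R$, and $\mathbb E\Gamma_v(\mathbf X)^2\le m\sigma^2$. Write $W^{\max}$ and $W^{\min}$ for the extremes of $W_0,\dots,W_T$.

**Lemma A.1 (Reversal).** $P^n(d\mathbf x)\,w_v(\mathbf x)\,K_v(\mathbf x,d\mathbf y)=P^n(d\mathbf y)\,K_v^*(\mathbf y,d\mathbf x)$.

*Proof.* Both kernels leave $D=\mathbf x_{-v}$ unchanged. Given $D$, both sides factor over $i\in I_v$, so it suffices to treat one coordinate. Write $L=\ell(\cdot;D)$ and $R=R(D)$. The left side is
$$
\frac{1-\theta}{1-\theta R}\,P(dx)\delta_x(dy)+\frac{\theta\{1-L(x)\}}{1-\theta R}\,P(dx)P(dy).
$$
One round of the reverse step from $y$ stops with sub-probability law $(1-\theta)\delta_y(dx)+\theta\{1-L(x)\}P(dx)$, and restarts with probability $\theta R$. Summing the geometric series and multiplying by $P(dy)$ gives the same measure. ∎

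**Lemma A.2.**

(a) If numbers in $[b,1]$, with $b>0$, have mean $A$ and variance $s^2$, then their geometric mean is at least $A-s^2/(2b^2)$.

(b) Let $a_t,b_t>0$. If $a_t/b_t$ is nondecreasing and $f_t$ is nonincreasing, then $\sum f_ta_t/\sum a_t\le\sum f_tb_t/\sum b_t$. The inequality is strict if $a_t/b_t$ is strictly increasing and $f$ is not constant.

*Proof.* For (a), average the inequality $\log x\ge\log A+(x-A)/A-(x-A)^2/(2b^2)$, and use $Ae^{-y}\ge A-y$ for $y\ge0$. For (b), the left side minus the right side, multiplied by $\sum a_t\sum b_t$, equals $\sum_{t<u}(f_t-f_u)(a_tb_u-a_ub_t)$. ∎

## Appendix B. Proofs for random centering

### B.1 Proof of Theorem 3.1

Fix the schedule and consider the pair $(\mathbf X^{(t-1)},\mathbf X^{(t)})$. Its law is $P^n(d\mathbf x)K_{v_t}(\mathbf x,d\mathbf y)$ under $\mathbb P_{t-1}$, and $P^n(d\mathbf y)K^*_{v_t}(\mathbf y,d\mathbf x)$ under $\mathbb P_t$. Given the pair, the rest of the path has the same law under both measures: earlier states come from reverse steps and later states from refresh steps.

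By Lemma A.1, $d\mathbb P_t=w_{v_t}(\mathbf X^{(t-1)})\,d\mathbb P_{t-1}$. Induction proves the first claim. Under $\mathbb P_t$ we have $\mathbf X^{(t)}=\mathbf X$, which gives (1). ∎

### B.2 Proof of Corollary 3.2

The event $\tilde R_\theta\ge U$ is the event $\hat W_V(\tilde R_\theta)\ge1/\alpha$. By the arithmetic–geometric mean inequality, $\hat W_V(\tilde R_\theta)\le W_V$. Markov's inequality and (1) give the coverage in (a). The bound on $U$ follows from Lemma A.2(a), applied to the numbers $1-\theta L_{t,i}$, together with $1-\alpha^{1/n}\le\log(1/\alpha)/n$.

For (b), write $1-\theta=e^{-\lambda}$. Convexity gives $1-\theta L\ge e^{-\lambda L}$ for $L\in[0,1]$. Hoeffding's lemma for a Bernoulli variable gives $1-\theta R\le e^{-\lambda R+\lambda^2/8}$. Hence
$$
W_V\ge\exp\{n\lambda(\tilde R_\theta-\hat R_\theta)-n\lambda^2/8\}.
$$
Apply Markov's inequality with $\lambda=\sqrt{8\log(1/\alpha)/n}$. ∎

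### B.3 Proof of Theorem 3.3

We may assume $n\theta\kappa\le1$. Then $\beta=\theta\sigma\sqrt n\le n\theta\kappa\le1$, and Lemma B.1 below and (1) give
$$
\mathbb E\max_t|W_t-1|\le2n\theta\Delta+C\beta\le Cn\theta\kappa .
$$
So the event $\mathcal G=\{W^{\min}\ge1/2\}$ has probability at least $1-Cn\theta\kappa$.

Put $Q=V^{-1}\sum_t(R_t-R^*)^2$. Since $\mathbf 1_{\mathcal G}\le2W_{t-1}$ for every $t$, (1) yields
$$
\mathbb E[\mathbf 1_{\mathcal G}Q]\le2\sigma^2,\qquad
\mathbb E[\mathbf 1_{\mathcal G}|\tilde R_\theta-R^*|]\le2\tau .
$$
The second bound and Markov's inequality prove the claim about $\tilde R_\theta-R^*$.

By definition, $1-\theta U=(\alpha W_V)^{1/n}\prod_t(1-\theta R_t)^{1/V}$. By Lemma A.2(a), the product lies between $1-\theta\tilde R_\theta-2\theta^2Q$ and $1$. On $\mathcal G$ we also have $(\alpha W_V)^{1/n}\ge1-\log(2/\alpha)/n$, so
$$
U-\tilde R_\theta\le2\theta Q+\frac{\log(2/\alpha)}{n\theta}.
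$$
Finally, $\mathbb P\{\mathcal G,\ 2\theta Q>1/(n\theta)\}\le4\beta^2\le4n\theta\kappa$. The last statement of the theorem follows by taking $x=\tau/\epsilon$ (or $x\downarrow0$ if $\tau=0$) and using Corollary 3.2(a). ∎

### B.4 Proof of Theorem 3.4

By Theorem 3.1, in a two-sided run every bounded $f$ satisfies
$$
\mathbb Ef({\rm path},S)=\frac1{T+1}\sum_{t=0}^T\mathbb E_0[W_t\,f({\rm path},t)]. \tag{3}
$$
Given the path, $S$ therefore equals $t$ with probability proportional to $W_t$. So $\mathsf p^*$ is the randomized probability integral transform of $S$, and is uniform.

Apply Lemma A.2(b) with $f_t=\mathbf 1(t<S)+\xi\mathbf 1(t=S)$, which is nonincreasing and not constant. For $q'>q$, the ratio $\hat W_t(q')/\hat W_t(q)$ is strictly increasing in $t$, so $\mathsf p$ is strictly decreasing. Also $\hat W_t(R_+)/W_t$ is nondecreasing and $\hat W_t(R_-)/W_t$ is nonincreasing, so $\mathsf p(R_+)\le\mathsf p^*\le\mathsf p(R_-)$. Continuity gives $\bar R$, and $\bar R\in\widehat{\rm CI}$ exactly when $\mathsf p^*\in[\alpha/2,1-\alpha/2]$. ∎

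### B.5 Proof of Theorem 3.5

Put $\delta=H_n/T=m\theta\nu/\sqrt n$, which tends to zero. Uniformly in $t\le T$ and $q\in[0,1]$,
$$
\log\frac{\hat W_t(q\pm h\nu/\sqrt n)}{\hat W_t(q)}
=-tm\log\Big(1\mp\frac{h\delta}{m(1-\theta q)}\Big)=\pm h\delta t+o(1). \tag{4}
$$
Let $\varphi$ be the standard normal density, and set
$$
g(u)=\varphi\{\Phi^{-1}(u)\},\qquad\Psi_H(u)=\int_{1/2}^u\frac{dx}{g(x)+1/H}.
$$
Define $\pi_H=\pi_H(a,h)$ by
$$
\int_0^{\pi_H}e^{h\Psi_H(u)}\,du=a\int_0^1e^{h\Psi_H(u)}\,du . \tag{5}
$$
The two inequalities follow from Lemma B.3 below, by (4) and the monotonicity of $\hat W_t(R_\pm)/W_t$.

As $H\to\infty$, $\Psi_H\to\Phi^{-1}$ pointwise, with $|\Psi_H|\le|\Phi^{-1}|$. Moreover,
$$
\int_0^\pi e^{h\Phi^{-1}(u)}du=e^{h^2/2}\,\Phi\{\Phi^{-1}(\pi)-h\}.
$$
Dominated convergence in (5) gives the stated limit. ∎

### B.6 Auxiliary lemmas

The first lemma shows that $W_t$ is driven by the error of ordinary cross-validation, evaluated at the current state.

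**Lemma B.1 (Linearization).** Use either of the two schedules. Suppose $\theta\le1/2$ and $\beta:=\theta\sigma\sqrt{Tm}\le1$, and put $\lambda=\theta/(1-\theta R^*)$. Then
$$
W_t=1-\lambda m\sum_{u=0}^{t-1}W_u\,\mathcal E(\mathbf X^{(u)})+N_t,
\qquad
\mathbb E_0\max_t|N_t|\le C\beta\sqrt{1+\theta Tm\Delta}.
$$

*Proof.* We first linearize one fold under $P^n$. Given $D=\mathbf X_{-v}$, write $w_v=\prod_i(1+\zeta_i)$, where
$$
\zeta_i=-\frac{\theta\{\ell(X_i;D)-R(D)\}}{1-\theta R(D)} .
$$
These variables are conditionally iid and centered, with variance $\gamma\le4\theta^2{\rm Var}\{\ell(X_0;D)\mid D\}$.

If $m\gamma\le1$, the conditional second moment of $w_v-1-\sum\zeta_i$ is $(1+\gamma)^m-1-m\gamma\le(m\gamma)^2$. If $m\gamma>1$, its conditional absolute mean is at most $2+\sqrt{m\gamma}$. In both cases the conditional absolute mean is at most $3m\gamma$. Also $|\sum\zeta_i+\lambda\Gamma_v|\le4\theta^2|R(D)-R^*||\Gamma_v|$, which has mean at most $4\theta^2\sigma^2\sqrt m$. Hence
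$$
\mathbb E|w_v-1+\lambda\Gamma_v|\le16m\theta^2\sigma^2 .
$$
Telescoping and using (1), we obtain
$$
\mathbb E_0\max_t\Big|W_t-1+\lambda\sum_{u=1}^tW_{u-1}\Gamma_{v_u}(\mathbf X^{(u-1)})\Big|\le16\beta^2 .
$$

Next we average over the schedule. Under $\mathbb P_0$, given the run through step $u-1$, the fold $v_u$ is uniform on a set $A_u$. This set consists of all folds for the iid schedule, and of the unvisited folds for the single pass. Let $\bar\Gamma_u$ be the average of $\Gamma_v(\mathbf X^{(u-1)})$ over $v\in A_u$. Write
$$
\Gamma_{v_u}(\mathbf X^{(u-1)})=m\mathcal E(\mathbf X^{(u-1)})+e_u+d_u,
\qquad d_u=\Gamma_{v_u}(\mathbf X^{(u-1)})-\bar\Gamma_u .
$$
For the iid schedule, $e_u=0$. For the single pass, (1) and the variance bound for sampling without replacement give $\mathbb E_0W_{u-1}|e_u|\le\sigma\sqrt{m/(V-u+1)}$. In both cases, $\lambda\sum_u\mathbb E_0W_{u-1}|e_u|\le4\beta$.

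The process $M_t=\lambda\sum_{u\le t}W_{u-1}d_u$ is a $\mathbb P_0$-martingale. The inequality of Davis (1970) states that $\mathbb E\max_t|M_t|\le C\,\mathbb E\{\sum_t(M_t-M_{t-1})^2\}^{1/2}$ for any martingale starting at zero. By (1),
$$
\mathbb E_0W_{u-1}d_u^2\le\mathbb E_0W_{u-1}\Gamma_{v_u}(\mathbf X^{(u-1)})^2\le m\sigma^2 .
$$
The Cauchy–Schwarz inequality now gives
$$
\mathbb E_0\max_t|M_t|\le C\lambda\,\mathbb E_0\Big(W^{\max}\sum_uW_{u-1}d_u^2\Big)^{1/2}\le C\beta\sqrt{y},
\qquad y:=\mathbb E_0W^{\max}.
$$
Here $1\le y<\infty$, since $W_0=1$ and each $W_t$ is bounded. Thus $\mathbb E_0\max_t|N_t|\le C\beta\sqrt y$. The representation itself and (1) give $y\le1+2\theta Tm\Delta+C\sqrt y$, so $y\le C(1+\theta Tm\Delta)$. ∎

Suppose that (2) holds and $\sigma+\sqrt n\Delta=O(\nu)$, as is the case under Assumption 1. Then $\beta=H_n(\sigma/\nu)\sqrt{V/T}\to0$ and $\theta Tm\Delta=O(1)$. Put $G=\sqrt n\,\mathcal E/\{\nu(1-\theta R^*)\}$, $G_u=G(\mathbf X^{(u)})$ and $N^{\max}=\max_t|N_t|$. Lemma B.1 becomes
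$$
W_t=1-\delta\sum_{u<t}W_uG_u+N_t,\qquad\mathbb E_0N^{\max}\to0. \tag{6}
$$

The next lemma says that, however it is centered using the path, the position of the observed data is nearly as dispersed as a standard Gaussian. Its last step is familiar from Gaussian isoperimetry (Bakry and Ledoux, 1996).

**Lemma B.2.** Suppose that Assumption 1 and (2) hold. Let $c\in\{0,\dots,T\}$ be any function of the path, and let $Y_n=\delta(S-c)$. If $Y_n$ converges in distribution along a subsequence to $Y$, with distribution function $F$, then $\Psi_H\circ F$ is 1-Lipschitz.

*Proof.* Fix $x\in\mathbb R$ and $\epsilon>0$. Let $\psi(y)=\Phi\{(y-x)/\epsilon\}$ and $\psi_t=\psi\{\delta(t-c)\}$. By (3) and Taylor's theorem,
$$
\delta(T+1)\,\mathbb E\psi'(Y_n)=\mathbb E_0\sum_{t=0}^TW_t(\psi_t-\psi_{t-1})+o(1).
$$
Insert (6). Since $\psi$ is increasing with values in $[0,1]$, the terms involving $N_t$ contribute at most $N^{\max}$. Summation by parts turns the remaining sum into
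$$
(W_T-N_T)\psi_T-\psi_{-1}+\delta\sum_{t<T}\psi_tW_tG_t .
$$
Take expectations, and use $\mathbb E_0W_T=1$, equation (3), and $\mathbf X^{(S)}=\mathbf X$. The missing term $t=T$ contributes $O(\delta)$, so
$$
\delta(T+1)\,\mathbb E\psi'(Y_n)\le1+\delta(T+1)\,\mathbb E[\psi(Y_n)G(\mathbf X)]+o(1).
$$

For every $z$ we have $\psi G\le z\psi+(G-z)_+$. Assumption 1 gives $\mathbb E\{G(\mathbf X)-z\}_+\to\mathbb E(Z-z)_+$, where $Z\sim N(0,1)$. Since $\inf_z\{zu+\mathbb E(Z-z)_+\}=g(u)$, passing to the limit yields
$$
\mathbb E\psi'(Y)\le g\{\mathbb E\psi(Y)\}+1/H .
$$
Let $F_\epsilon(x)=1-\mathbb E\psi(Y)$. Because $g(1-u)=g(u)$, this reads $F_\epsilon'\le g(F_\epsilon)+1/H$. Hence $\Psi_H\circ F_\epsilon$ is 1-Lipschitz. Let $\epsilon\to0$ at continuity points of $F$, and extend to all points by right-continuity. ∎

**Lemma B.3.** Suppose that Assumption 1 and (2) hold, and let $h>0$. Let $q$, $\rho_t$ and $r_t$ be functions of the path, with $\rho_t$ nondecreasing in $t$ and $\max_t|r_t|\to0$ in probability.

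(a) If $\log\{\hat W_t(q)/W_t\}=h\delta t+\rho_t+r_t$, then $\liminf\mathbb P\{\mathsf p(q)<a\}\ge\pi_H(a,h)$.

(b) If $\log\{\hat W_t(q)/W_t\}=-h\delta t-\rho_t+r_t$, then $\liminf\mathbb P\{\mathsf p(q)>1-a\}\ge\pi_H(a,h)$.

*Proof.* (a) Let $c$ be the smallest index with $\sum_{t\le c}\hat W_t(q)>a\sum_t\hat W_t(q)$, and let $Y_n=\delta(S-c)$. If $Y_n<0$, then $\mathsf p(q)<a$. Since $|Y_n|\le H_n$, every subsequence has a further subsequence along which $Y_n$ converges in distribution to some $Y$. Its distribution function $F$ is continuous by Lemma B.2. It therefore suffices to show $F(0)\ge\pi_H$.

Choose $\gamma_n\to0$ such that $\mathcal G=\{\max_t|r_t|\le\gamma_n\}$ has probability tending to one. By the choice of $c$,
$$
(1-a)\sum_{t\le c}\hat W_t(q)\ge a\sum_{t>c}\hat W_t(q).
$$
Divide by $e^{h\delta c+\rho_c}$ and use the monotonicity of $\rho$. On $\mathcal G$ this gives
$$
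(1-a)e^{2\gamma_n}\sum_{t\le c}W_te^{h\delta(t-c)}\ge a\sum_{t>c}W_te^{h\delta(t-c)} .
$$
Multiply by $\mathbf 1_{\mathcal G}/(T+1)$, take $\mathbb E_0$, apply (3), and pass to the limit:
$$
(1-a)\,\mathbb E[e^{hY};Y\le0]\ge a\,\mathbb E[e^{hY};Y>0].
$$

Put $Y'=\Psi_H\{F(Y)\}-\Psi_H\{F(0)\}$. By Lemma B.2, $Y\le Y'$ when $Y\le0$, and $Y\ge Y'$ when $Y>0$. So the last inequality remains true with $e^{hY'}$ in place of $e^{hY}$. Since $F(Y)$ is uniform,
$$
(1-a)\int_0^{F(0)}e^{h\Psi_H(u)}du\ge a\int_{F(0)}^1e^{h\Psi_H(u)}du .
$$
By (5), $F(0)\ge\pi_H$.

(b) Let $c$ be the largest index with $\sum_{t\ge c}\hat W_t(q)>a\sum_t\hat W_t(q)$. Then $S>c$ implies $\mathsf p(q)>1-a$. Repeat the argument with $-Y$ in place of $Y$. Its distribution function also satisfies the conclusion of Lemma B.2, because $\Psi_H(1-u)=-\Psi_H(u)$. ∎

## Appendix C. Proof of Proposition 5.1

We use polynomial interpolation, as in the secret sharing scheme of Shamir (1979).

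**Construction.** Fix a prime $Q\ge16N^3$. An observation is $(J,Z,Y_0,\dots,Y_N)$, where $J$ and $Z$ are independent and uniform on $\{1,\dots,d\}$ and $\mathbb F_Q$. We call $J$ the cell of the observation.

We put a prior on $P$. For each cell $j$ and each $0\le e\le N$, independently draw a fair bit $\omega_{je}$ and a uniform polynomial $f_{je}$ over $\mathbb F_Q$ of degree less than $e$, with $f_{j0}=0$. In cell $j$, set $Y_e=f_{je}(Z)$ if $\omega_{je}=0$. If $\omega_{je}=1$, let $Y_e$ be independent uniform noise.

At a test point in cell $j$, the algorithm counts the number $e=e_j(D)$ of training points in that cell. It interpolates their pairs $(Z,Y_e)$ by a polynomial of degree less than $e$. Its loss is one unless this polynomial predicts the coordinate $Y_e$ of the test point. If the training values of $Z$ are not distinct, the loss is one. When they are distinct,
$$
R(D)=\frac{1-1/Q}{d}\sum_j\omega_{j,e_j(D)} .
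$$

**The target is uncertain.** With probability at least $7/8$, the $N$ values of $Z$ are distinct. Condition on this event and on all values of $(J,Z)$, and let $e_j$ be the full-sample cell counts. The $e_j$ observed values of $Y_{e_j}$ in cell $j$ are iid uniform, whatever the value of $\omega_{j,e_j}$. So the bits $\omega_{j,e_j}$ remain independent and fair given the data, all other bits, and any randomness of the procedure.

Given these, the target is a constant plus
$$
\frac{1-1/Q}{d}\sum_j\mu_j\,\omega_{j,e_j},
$$
where $\mu_j$ is the $\mu$-probability that $A$ contains all observations in cell $j$. We have $\sum_j(1-\mu_j)\le k\le d/2$, and hence $\sum_j\mu_j^2\ge d/4$. By the Berry–Esseen theorem, $\sum_j\mu_j\omega_{j,e_j}$ falls in a given interval of length $L$ with probability at most $C(L+1)/\sqrt d$.

Take $L=4c\sqrt d$, with $c$ small and $d_0$ large. The probability in the proposition then has prior mean at most $1/4$. So it exceeds $1/2$ with prior probability at most $1/2$.

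**Cross-validation is accurate.** Outside an event of probability at most $(N^2+n)/Q$, the values of $Z$ are distinct and no noise label is guessed correctly. In that case,
$$
\hat R_{\rm cv}=\frac1n\sum_v\sum_{i\in I_v}\omega_{J_i,e_{J_i}(\mathbf X_{-v})},\qquad
\tilde R=\frac{1-1/Q}{Vd}\sum_{v,j}\omega_{j,e_j(\mathbf X_{-v})}.
$$
Given the cells, and apart from the factor $1-1/Q$, both right sides are weighted averages of fair bits. The total weight of cell $j$ is $n_j/n$ in the first and $1/d$ in the second, where $n_j$ is its count in $\mathbf X$.

Different cells are independent, so the conditional variances are at most $\sum_j(n_j/n)^2$ and $1/d$. The former has mean at most $1/d+1/n\le2/d$. Thus the prior mean of $\Delta$ is at most $C/\sqrt d$, and $\Delta>4C/\sqrt d$ has prior probability at most $1/4$.

Some $P$ therefore avoids both exceptional sets. Since $\sigma/\sqrt n\le1/\sqrt d$, this $P$ proves the claim. ∎

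## Appendix D. Proofs for deterministic centering

### D.1 Proof of Theorem 6.1

By Jensen's inequality over the folds and Hoeffding's lemma, $\mathbb Ee^{z\sqrt n\mathcal E(\mathbf X)}\le e^{Vz^2/8}$ for all $z$. So in either case of (a), the representation (6) holds, and for some $B<\infty$ and all $K>0$,
$$
\limsup_n\mathbb E\{|G(\mathbf X)|-K\}_+\le Be^{-K^2/B}.
$$

We first compare $W^{\max}$ with $W^{\min}$. Fix $K$ and put
$$
\Xi=2N^{\max}+\delta\sum_{u<T}W_u(|G_u|-K)_+ .
$$
By (1), $\limsup_n\mathbb E_0\Xi\le HBe^{-K^2/B}$. By (6), for $t<t'$,
$$
|W_{t'}-W_t|\le\Xi+K\delta\sum_{t\le u<t'}W_u .
$$
For large $n$ we have $K\delta\le1/2$. Let $t_0$ minimize $W_t$. Then for every $t$,
$$
W_t\le2(W^{\min}+\Xi)+2K\delta\sum_uW_u,
$$
where the sum runs over the indices from $t_0$ toward $t$, excluding $t$. The discrete Gronwall inequality gives
$$
W^{\max}\le2e^{2KH_n}(W^{\min}+\Xi).
$$

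Now let $\Lambda=m\theta\sum_t|R_t-R^*|$. By (1),
$$
\mathbb E_0[W^{\min}\Lambda]\le Tm\theta\tau=H_n\sqrt n\,\tau/\nu\to0 .
$$
For $\gamma>0$, equation (3) therefore gives
$$
\limsup_n\mathbb P(\Lambda>\gamma)\le\limsup_n\mathbb E_0[W^{\max}\mathbf 1(\Lambda>\gamma)]\le2HB\,e^{2KH-K^2/B}.
$$
Letting $K\to\infty$ shows that $\Lambda\to0$ in probability.

For $\theta\le1/2$ and $q\in[0,1]$,
$$
\max_t\big|\log\{\hat W_t(q)/W_t\}\big|\le2\Lambda+2Tm\theta|q-R^*| .
$$
This tends to zero in probability for $q=R^*$. It does so also for $q=\tilde R$, since $\mathbb E|\tilde R-R^*|\le\tau$. In both cases $\mathsf p(q)/\mathsf p^*\to1$ in probability, and (a) follows from Theorem 3.4.

For (b), combine the case $q=R^*$ with (4), and apply Lemma B.3 with $\rho_t=0$. ∎

### D.2 Proof of Proposition 6.2

Let
$$
\rho_t=\min\Big[1,\Big(\frac{1-\theta q}{1-\theta R_t}\Big)^m\Big],
\qquad\text{so that}\qquad
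\prod_{u\le t}\rho_u\le\frac{W_t}{\hat W_t(q)} .
$$
On the event in question,
$$
1=\prod_{u\le V}\rho_u+\sum_{t=1}^V(1-\rho_t)\prod_{u<t}\rho_u
\le\alpha W_V+\frac1b\sum_{t=1}^VW_{t-1}(1-\rho_t).
$$
The right side is always nonnegative, so its expectation bounds the probability of the event. Bernoulli's inequality gives $1-\rho_t\le\min\{1,m\theta(q-R_t)_+/(1-\theta)\}$. The result follows from (1). ∎
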